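\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\title{The Dirichlet isospectral problem for arbitrary simply connected domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Dirichlet spectrum of a simply connected plane domain, with no assumption on its boundary, determines whether the boundary has finite length and square integrable curvature. It also determines the length and the integral of the squared curvature. As a consequence, there are non-circular drums that can be heard among all simply connected domains.
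\end{abstract}

\maketitle

\section{Introduction}

In \cite{kac}, Kac asked whether a plane domain $\Omega$ is determined, up to congruence, by the eigenvalues $0<\lambda_1<\lambda_2\le\cdots$ of the problem
\[
-\frac{\pa^2u}{\pa x^2}-\frac{\pa^2u}{\pa y^2}=\lambda u,\qquad u\in H^1_0(\Omega).
\]
Gordon, Webb, and Wolpert \cite{gww} showed that in general it is not. Their examples are simply connected polygons.

The positive results differ in the class of domains that are allowed to compete. Triangles can be heard among triangles \cite{durso,grma}, and Hezari, Lu, and Rowlett \cite{hlr} proved that non-obtuse trapezoids can be heard among non-obtuse trapezoids. Zelditch \cite{zel} treated generic analytic domains with a reflection symmetry. Watanabe's ovals \cite{wat} and ellipses of small eccentricity \cite{hz} can be heard among all smooth domains. To our knowledge, the disk is the only domain known to be audible when nothing is assumed about the boundary of the competitor, or even when it is only assumed to be Lipschitz.

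One is therefore led to ask whether the regularity of the boundary can itself be heard. Brossard and Carmona \cite{bc} related the heat trace to the Minkowski dimension of the boundary, and Brown \cite{brown} showed that the perimeter is audible among Lipschitz domains. Lu and Rowlett \cite{lr} proved that corners can be heard among simply connected piecewise smooth domains; see also \cite{nrs}. Recently Zhou \cite{zhou} showed that analyticity can be heard among smooth strictly convex domains. The results on the perimeter, corners, and analyticity all start from a class in which the boundary is already fairly regular. Here we make no such assumption.

By a \emph{drum} we mean a simply connected domain $\Omega\subset\R^2$ of finite area $|\Omega|$. Let $\varphi:\D\to\Omega$ be a Riemann map and let $\Omega_\rho=\varphi(\rho\D)$. The lengths of the curves $\pa\Omega_\rho$ increase with $\rho$, and their limit $L(\Omega)\in(0,\infty]$ is the \emph{perimeter} of $\Omega$. When it is finite, the boundary values of $\varphi$ trace a closed rectifiable curve of that length. We denote its arclength parametrization by $\gamma$ and call it the \emph{boundary curve}. For a Jordan domain these notions have their usual meaning, while a slit is traversed twice. The \emph{bending energy} is
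\[
\cE(\Omega)=\int_0^{L}|\gamma''(s)|^2\,ds=\int_0^L\kappa^2\,ds
\]
if $L=L(\Omega)<\infty$ and $\gamma\in W^{2,2}(\R/L\Z)$. Otherwise we put $\cE(\Omega)=\infty$. Our main results are the following.

\begin{theorem}\label{th:main}
Dirichlet isospectral drums have the same perimeter and the same bending energy, whether these are finite or infinite. In particular, a drum that is isospectral to a smoothly bounded drum has a boundary curve of class $W^{2,2}\subset C^{1,1/2}$.
\end{theorem}

\begin{theorem}\label{th:oval}
For every sufficiently small $\eps>0$ there is a drum $O_\eps$ with real analytic boundary, perimeter $2\pi$, and area $\pi-\eps^2$, such that every drum Dirichlet isospectral to $O_\eps$ is congruent to $O_\eps$.
\end{theorem}

The domains $O_\eps$ minimize the bending energy for given area and perimeter. The idea of hearing such minimizers, among smooth domains, is due to Watanabe \cite{wat}.

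Both theorems come from the heat trace $Z(t)=\sum_k e^{-t\lambda_k}$. For a smoothly bounded drum it is classical \cite{sw,smith} that
\begin{equation}\label{classical}
Z(t)=\frac{|\Omega|}{4\pi t}-\frac{L}{8\sqrt{\pi t}}+\frac16+\frac{\sqrt t}{256\sqrt\pi}\int_0^L\kappa^2\,ds+O(t),\qquad t\downarrow0.
\end{equation}
We show that these four terms are correct for \emph{every} drum, in the following sense.

\begin{theorem}\label{th:heat}
Let $\Omega$ be a drum and $L=L(\Omega)$.
\begin{enumerate}
\item We have $\displaystyle\lim_{t\downarrow0}\sqrt t\Big(\frac{|\Omega|}{4\pi t}-Z(t)\Big)=\frac{L}{8\sqrt\pi}\in(0,\infty]$.
\end{enumerate}
Suppose that $L<\infty$, and define $R(t)$ by
\[
Z(t)=\frac{|\Omega|}{4\pi t}-\frac{L}{8\sqrt{\pi t}}+\frac16+R(t).
\]
\begin{enumerate}\setcounter{enumi}{1}
\item There are absolute constants $c,C>0$ such that $R(t)\ge-\min\{\frac16,Ce^{-c|\Omega|/t}\}$ for all $t>0$.
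\item We have $\displaystyle\lim_{t\downarrow0}\frac{R(t)}{\sqrt t}=\frac{\cE(\Omega)}{256\sqrt\pi}\in(0,\infty]$.
\item If $\Omega$ has a corner, then $\liminf_{t\downarrow0}R(t)>0$.
\end{enumerate}
\end{theorem}

Part (1) extends Brown's formula to all drums. Part (2) contains the sharp inequality $Z(t)\ge |\Omega|/(4\pi t)-L/(8\sqrt{\pi t})$, valid for every drum and every $t$; for related bounds on convex domains see \cite{vdb}. Part (4) extends the theorem of Lu and Rowlett, since the boundary away from the corner may now be arbitrary.

The proof rests on a positivity property. The heat trace measures the positions in which a Brownian loop fits inside $\Omega$, a point of view that goes back to Kac. Hadwiger's containment argument from integral geometry \cite{had,san} bounds the measure of the positions in which the convex hull of the loop fits. The average of this bound turns out to be exactly the first three terms of \eqref{classical}. Up to an exponentially small error, $R(t)$ is thus an integral of a non-negative quantity, and irregularities of the boundary cannot cancel one another. That the existence of a heat coefficient can force Sobolev regularity was shown for Schr\"odinger potentials, by a different method, by Smith and Zworski \cite{sz}.

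We do not know whether the conclusion of Theorem \ref{th:main} can be improved from $W^{2,2}$ to $C^\infty$, and we do not settle Kac's question for general convex or smooth domains. The role of simple connectivity is explained in Remark \ref{holes}.

\subsection{Organization of the paper}
Section \ref{s:heat} recalls some facts about the boundary curve and shows that the heat trace bounds the perimeter. In Section \ref{s:defect} we express $R(t)$ through a non-negative containment defect. Section \ref{s:regular} computes the contribution of a boundary with finite bending energy, and Section \ref{s:singular} shows that every other boundary contributes more. The three theorems are proved in Section \ref{s:proof}.

\section{The heat trace and the perimeter}\label{s:heat}

\subsection{The boundary curve}
Suppose that $L<\infty$, so that $\varphi'$ belongs to the Hardy space $H^1$. We use the following classical facts \cite[Chapters 2 and 3]{duren}. The map $\varphi$ is continuous on $\overline\D$ and absolutely continuous on $\pa\D$. As $\rho\to1$, the functions $\varphi'(\rho e^{i\alpha})$ converge in $L^1$ and almost everywhere to a limit $\varphi'(e^{i\alpha})$, which is almost everywhere nonzero. Finally, $\frac{d}{d\alpha}\varphi(e^{i\alpha})=ie^{i\alpha}\varphi'(e^{i\alpha})$ almost everywhere.

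Suppose that $\gamma$ has two one-sided tangent rays at a point $p=\gamma(s_0)$ corresponding to $\zeta\in\pa\D$. By Lindel\"of's theorem \cite[Theorem 3.7]{pom}, these rays bound a sector, of opening $\sigma\in[0,2\pi]$, with the following properties. The image of the radius ending at $\zeta$ is tangent at $p$ to the axis of the sector. For each $\eps>0$ and every sufficiently small disk $N$ centered at $\zeta$, the set $U=\varphi(\D\cap N)$ lies in the coaxial sector of opening $\sigma+\eps$. Since $\Omega\cap\pa U$ stays away from $p$, it follows that $U$ contains all points close to $p$ of the coaxial open sector of opening $\sigma-\eps$.

\begin{defn}
We say that $\Omega$ has a \emph{corner} at $s_0$ if both one-sided tangents exist and $\sigma\ne\pi$. Cusps and tips of slits are included.
\end{defn}

\begin{lemma}\label{box}
Suppose that $\gamma$ is of class $C^1$. There is $r_0>0$ with the following property. For each $s$, take Cartesian coordinates with origin $\gamma(s)$ and $x$-axis along $\gamma'(s)$, with the $y$-axis pointing to its left. Then an arc of $\gamma$ around $s$ is a graph $y=f(x)$, $|x|\le r_0$, with $|f'|\le\frac1{10}$, and $\Omega$ contains the set $\{|x|<r_0,\ f(x)<y<r_0\}$.
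\end{lemma}

\begin{proof}
The curve $\gamma$ is injective on short arcs. Hence for small $N$ the set $U=\varphi(\D\cap N)$ is a Jordan domain whose boundary near $\gamma(s)$ is a $C^1$ graph. It contains a one-sided neighborhood of this graph, on the left because $\varphi$ preserves orientation. Compactness gives a uniform $r_0$.
\end{proof}

We call this set the \emph{box at $s$}.

\subsection{Brownian loops}
Let $\omega$ be the range of the planar Brownian bridge from $0$ to $0$ of duration one, associated with $\pa_x^2+\pa_y^2$. Let $m$ be the measure $dx\,d\vartheta/2\pi$ on the group of orientation preserving motions $g$, where $x$ is the translation and $\vartheta$ the angle of rotation. By the Feynman--Kac formula and the rotation invariance of $\omega$,
\begin{equation}\label{fk}
4\pi t\,Z(t)=\int_\Omega\PP(x+\sqrt t\,\omega\subset\Omega)\,dx=\E\,m\{g: g(\sqrt t\,\omega)\subset\Omega\}.
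\end{equation}
In particular $4\pi tZ(t)\to|\Omega|$, so the area is a spectral invariant.

Let $K_\omega$ be the convex hull of $\omega$. It has nonempty interior almost surely, and its diameter has Gaussian tails. Let $h$ be its support function. In a fixed direction, $h$ is the maximum of a one-dimensional bridge, so $\PP(h>v)=e^{-v^2}$. Thus $\E h=\sqrt\pi/2$ and $\E h^2=1$. The derivative $h'$ is the value of the independent transverse bridge at the time $\tau$ of the maximum. This time is uniformly distributed, so $\E h'^2=\int_0^12\tau(1-\tau)\,d\tau=\frac13$. The formulas $|\pa K_\omega|=\int_0^{2\pi} h$ and $|K_\omega|=\frac12\int_0^{2\pi}(h^2-h'^2)$ now give the known values (see \cite{gold})
\begin{equation}\label{hull}
\E|\pa K_\omega|=\pi^{3/2},\qquad \E|K_\omega|=\frac{2\pi}3.
\end{equation}

\begin{prop}\label{perimeter}
For every drum,
$\displaystyle\liminf_{t\downarrow0}\frac{|\Omega|-4\pi tZ(t)}{\sqrt t}\ge\frac{\sqrt\pi}{2}L(\Omega)$.
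\end{prop}

\begin{proof}
Put $r=\sqrt t$. By \eqref{fk} the numerator is $\int_\Omega\PP(x+r\omega\not\subset\Omega)\,dx$. We may assume that it is $O(r)$ along a sequence $r\to0$.

We first show that $L<\infty$. With positive probability, $\omega$ separates the disk of radius $3$ about the origin from infinity. Every component of $\R^2\setminus\Omega$ is unbounded, so the integrand is bounded below on the set of $x\in\Omega$ within distance $3r$ of $\pa\Omega$. Along the sequence, this set therefore has area $O(r)$.

Take the closed squares of the grid $r\Z^2$ that lie in $\Omega$. Let $G_r$ be the component, containing $\varphi(0)$, of the interior of their union. It is simply connected because $\Omega$ is. A square of $G_r$ with a side on $\pa G_r$ is adjacent to a square not contained in $\Omega$, so it lies within distance $3r$ of $\pa\Omega$. There are $O(1/r)$ such squares, and hence $L(G_r)\le C$. By Carath\'eodory's kernel theorem, the normalized Riemann maps of $G_r$ converge locally uniformly to $\varphi$. Thus $L(\Omega_\rho)\le C$ for all $\rho<1$, and $L\le C$.

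Now substitute $x=\varphi((1-rv)\zeta)$ with $\zeta=e^{i\alpha}$ and $v>0$. For almost every $\alpha$, the radial limit $\varphi'(\zeta)\neq0$ exists and the boundary curve has derivative $i\zeta\varphi'(\zeta)$. Translate $x$ to the origin and dilate by $1/r$. The boundary curve near $\zeta$ then converges, locally uniformly as a parametrized curve, to a line at distance $v|\varphi'(\zeta)|$ from the origin. If $\omega$ has a point strictly beyond this line, then by connectedness it meets the dilated curve for all small $r$. Fatou's lemma shows that the lower limit in the proposition is at least
\[
\int_0^{2\pi}\!\!\int_0^\infty|\varphi'(\zeta)|^2\,\PP\big(h>v|\varphi'(\zeta)|\big)\,dv\,d\alpha=L\,\E h=\frac{\sqrt\pi}2L.\qedhere
\]
\end{proof}

\section{The containment defect}\label{s:defect}

From now until Section \ref{s:proof} we assume that $L<\infty$. The letter $S$ denotes a compact connected set whose convex hull $K$ has nonempty interior. We parametrize $\pa K$ counterclockwise by arclength, as $k(u)$, starting from a point of $S$. The extreme points of $K$ belong to $S$, so each component of $\pa K\setminus S$ is an open segment. We call such a segment a \emph{bay} of $S$.

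\begin{defn}
The \emph{containment defect} of $S$ in $\Omega$ is
\[
B(S)=B_\Omega(S)=m\{g:gS\subset\Omega\}-|\Omega|+\frac{L\,|\pa K|}{2\pi}-|K|.
\]
\end{defn}

By \eqref{fk} and \eqref{hull},
\begin{equation}\label{RB}
R(t)=\frac{\E B(\sqrt t\,\omega)}{4\pi t}.
\end{equation}
By monotone convergence, $B_{\Omega_\rho}(S)\to B_\Omega(S)$ as $\rho\to1$.

We use two formulas of integral geometry; see \cite[Chapter 7]{san}, and \cite{fed} for general convex $K$. A \emph{crossing} of a motion $g$ is a triple $(s,u,\psi)$ such that $gk(u)=\gamma(s)$ and $\psi$ is the angle from $\gamma'(s)$ to the tangent of $g\pa K$ at $gk(u)$. The triple determines $g$. If $\gamma$ is $C^1$, almost every $g$ has finitely many crossings, all transversal, and Poincar\'e's formula states that for $F\ge0$
\begin{equation}\label{poincare}
\int\sum_{\text{crossings of }g}F(s,u,\psi)\,dm(g)=\frac1{2\pi}\iiint F(s,u,\psi)\,|\sin\psi|\,ds\,du\,d\psi .
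\end{equation}
If $\Omega$ is a smooth Jordan domain, Blaschke's formula for the Euler characteristic states that
\begin{equation}\label{blaschke}
\int\chi(\overline\Omega\cap gK)\,dm(g)=|\Omega|+|K|+\frac{L\,|\pa K|}{2\pi}.
\end{equation}

An \emph{arc} of $g$ is a component of $\Omega\cap g\pa K$ other than the whole curve $g\pa K$. Each arc borders exactly one component $V$ of $\Omega\cap\operatorname{int}gK$. Let $n_V$ be the number of arcs bordering $V$, and put
\[
b_1(g)=\sum_{V:\,n_V\ge1}(n_V-1),\qquad
b_2(g)=\begin{cases}1&\text{if } gS\subset\Omega\text{ and }gK\not\subset\Omega,\\0&\text{otherwise.}\end{cases}
\]
As we shall see, $b_1$ detects convex bending of the boundary and $b_2$ detects concave bending.

\begin{prop}\label{defect}
We always have $B(S)\ge-|K|$. If $|K|<|\Omega|$, then
\begin{equation}\label{positive}
B(S)\ge\int(b_1+b_2)\,dm\ge0,
\end{equation}
and the first inequality is an equality when $\gamma$ is $C^1$.
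\end{prop}

\begin{proof}
Let $n(g)$ be the number of arcs, and let $c(g)$ be the number of components $V$ with $n_V\ge1$, so that $n=b_1+c$. When $\gamma$ is $C^1$, Lemma \ref{box} shows that for almost every $g$ each crossing is an end of exactly one arc. There are then $2n$ crossings, and \eqref{poincare} gives
\begin{equation}\label{arcs}
\int n\,dm=\frac{L\,|\pa K|}\pi.
\end{equation}

Suppose first that $\Omega$ is a smooth Jordan domain. The components $V$ are simply connected, and $n_V=0$ only if $gK\subset\Omega$ or $\Omega\subset gK$. Hence for almost every $g$,
\[
\chi(\overline\Omega\cap gK)-n(g)=\mathbf 1_{gK\subset\Omega}+\mathbf 1_{\Omega\subset gK}-b_1(g).
\]
We integrate this using \eqref{blaschke} and \eqref{arcs}. Since $m\{gS\subset\Omega\}=m\{gK\subset\Omega\}+\int b_2\,dm$, we obtain
\[
B(S)=\int(b_1+b_2)\,dm-m\{g:\Omega\subset gK\}.
\]
The last measure is at most $|K|$, and it vanishes when $|K|<|\Omega|$. This proves the proposition in the smooth case. Applying it to $\Omega_\rho$ gives $B(S)\ge-|K|$ in general.

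Now let $|K|<|\Omega|$, and mark the quantities belonging to $\Omega_\rho$ by a superscript. The smooth case and monotone convergence give
\[
\lim_{\rho\to1}\int b_1^\rho\,dm=B(S)-\int b_2\,dm.
\]
Fix $g$ and finitely many arcs in $\Omega$. For $\rho$ close to $1$ they contain distinct arcs in $\Omega_\rho$, which can be chosen to border a common component exactly when the original arcs do. Therefore $b_1\le\liminf b_1^\rho$ and $c\le\liminf c^\rho$. Fatou's lemma for $b_1$ proves \eqref{positive}. If $\gamma$ is $C^1$, then $\int n^\rho\,dm\to\int n\,dm$ by \eqref{arcs}. Fatou's lemma for $c$ then gives $\int b_1\,dm\ge\lim\int b_1^\rho\,dm$, which is the asserted equality.
\end{proof}

\section{Boundaries of finite bending energy and their contribution}\label{s:regular}

In this section $\gamma$ is $C^1$, and $\theta$ is a continuous function with $\gamma'=e^{i\theta}$. We assume that $\diam K\le r_1$, where $r_1\le r_0/10$ is so small that $|K|<|\Omega|$ and
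\[
\beta(s):=\sup\{|\theta(s')-\theta(s)|:|s'-s|\le2\diam K\}\le\tfrac14.
\]
We first attach the counts $b_1$ and $b_2$ to individual crossings. A crossing $(s,u,\psi)$ is described in the coordinates of the box at $s$.

\begin{defn}
A crossing is \emph{of type 1} if $0<\psi<\pi$ and the arc that starts there ends at a point of the graph with $x>0$. It is \emph{of type 2} if $-\pi<\psi<0$, $gS\subset\Omega$, and $u$ is the least parameter for which $gk(u)\notin\Omega$. We write $\chi_1$ and $\chi_2$ for the indicator functions of the two types.
\end{defn}

\begin{lemma}\label{types}
We have
\begin{equation}\label{Bformula}
B(S)=\frac1{2\pi}\iiint(\chi_1+\chi_2)\,|\sin\psi|\,ds\,du\,d\psi.
\end{equation}
At a crossing of type 1, the angle $\psi$ is at most the angle of inclination of the segment joining the ends of the arc. At a crossing of type 2, the set $gS$ lies above the graph. In both cases $|\sin\psi|\le\beta(s)$.
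\end{lemma}

\begin{proof}
Let $g$ have finitely many crossings, all transversal. A component $V$ with $n_V\ge1$ lies in the box at any of its crossings. Its boundary is a Jordan curve made alternately of arcs and of pieces of the graph. Going counterclockwise around $V$, we traverse the pieces of the graph from left to right. By planarity we also meet them, cyclically, in their order from left to right. So exactly one of the $n_V$ arcs ends to the left of its starting point, and $b_1(g)$ is the number of crossings of type 1.

Since $\Omega$ is simply connected, $gK\not\subset\Omega$ implies $g\pa K\not\subset\Omega$. Hence $b_2(g)$ is the number of crossings of type 2. Now \eqref{Bformula} follows from Proposition \ref{defect} and \eqref{poincare}.

For a crossing of type 1, let $\nu$ be the inclination of the segment joining the ends of the arc, so that $|\nu|\le\beta(s)$. By convexity of $K$, the arc lies on or below the line through its ends. If $\psi>\nu$, this forces $\psi\ge\pi+\nu$. The arc would then start into $\{x<0\}$ and would have to cross the negative $y$-axis to reach its endpoint. This is impossible, because it stays above the graph. Thus $0<\psi\le\nu$.

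For a crossing of type 2, the point $k(u)$ lies in a bay. The image of the part of the bay before $k(u)$ lies in $\Omega$ and approaches the graph from above, so its initial point lies above the graph. That point belongs to $gS$, which is connected and does not meet the graph. Hence all of $gS$ lies above the graph. In particular both ends of the bay do. They are on opposite sides of the origin on a line of inclination $\psi$, so $|\sin\psi|\le\beta(s)$.
\end{proof}

For almost every $u$, define
\[
\ell_+(u)=\max\{\ell\ge0:k(u)+\ell k'(u)\in K\},\qquad
\ell_-(u)=\min\{\ell\ge0:k(u+\ell)\in S\}.
\]
We write $\kappa_\pm\ge0$ for the positive and negative parts of $\kappa=\theta'$. We use the maximal function $M\kappa(s)=\sup_{v>0}v^{-1}\int_{s-v}^{s+v}|\kappa|$, which belongs to $L^2$ when $\kappa$ does.

\begin{prop}\label{limit}
Suppose that $\cE(\Omega)<\infty$. For every $S$,
\[
\lim_{r\to0}\frac{B(rS)}{r^3}=\frac1{16\pi}\Big(\int\ell_+^2\,du\int\kappa_+^2\,ds+\int\ell_-^2\,du\int\kappa_-^2\,ds\Big).
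\]
Moreover $B(rS)\le Cr^3(\diam K)^3\,\cE(\Omega)$ whenever $r\diam K\le r_1$, with an absolute constant $C$.
\end{prop}

\begin{proof}
For the set $rS$ we have $\beta(s)\le2r\diam K\cdot M\kappa(s)$. The upper bound follows from Lemma \ref{types}, because the integral over $\psi$ in \eqref{Bformula} is at most $C\beta(s)^2$.

To find the limit, fix $S$. For small $r$ there are no crossings of type 2 with $\psi$ near $-\pi$. Indeed, at such a crossing $g(rS)$ would lie between the graph and the line of the bay. It would then be contained in a strip of width $o(r)$, uniformly in $s$, whereas $K$ has interior. In \eqref{Bformula} we may therefore substitute $\psi=r\eta$ for type 1 and $\psi=-r\eta$ for type 2, with $0<\eta\le C\diam K\cdot M\kappa(s)$. We also rescale $u$ by $r$. By dominated convergence, it remains to find the pointwise limits of $\chi_1$ and $\chi_2$.

Let $s$ be a Lebesgue point of $\kappa$, and write $\kappa=\kappa(s)$. After dilating the box by $1/r$, the graph becomes
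\[
y=\tfrac12r(\kappa+o(1))x^2,\qquad |x|\le\diam K,
\]
with $o(1)$ uniform in $x$.

\emph{Type 1.} If $\eta<\kappa\ell_+(u)/2$, then for small $r$ the straight part of $\pa K$ following $k(u)$ meets the graph again, so $\chi_1=1$. Conversely, suppose that $\chi_1=1$ along a sequence $r\to0$. By Lemma \ref{types} the abscissa $x_r$ of the endpoint of the arc satisfies $\eta\le\frac12(\kappa+o(1))x_r$. In particular $\kappa>0$. A limit of these endpoints is a point of $K$ on the forward tangent ray at $k(u)$, at distance at least $2\eta/\kappa$. Hence $\eta\le\kappa\ell_+(u)/2$.

\emph{Type 2.} If $\chi_2=1$ along a sequence $r\to0$, then $\ell_-(u)>0$ and the far end of the bay lies above the graph. This gives $\kappa<0$ and $\eta\le|\kappa|\ell_-(u)/2$. Conversely, suppose that $\kappa<0$ and $\eta<|\kappa|\ell_-(u)/2$. The set $K$ lies on or above the line $y=-x\tan(r\eta)$. So the points of $K$ on or below the graph have $0\le x\le2\eta/|\kappa|+o(1)$ and lie within $O(r)$ of this line. They are therefore within $o(1)$ of a compact segment in the bay. For small $r$, none of them belongs to $S$, and those on $\pa K$ lie in the bay, at or after $k(u)$. Thus $\chi_2=1$.

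The limiting integrals over $\eta$ are $\int_0^{\kappa_\pm\ell_\pm/2}\eta\,d\eta=\kappa_\pm^2\ell_\pm^2/8$, and the proposition follows.
\end{proof}

\begin{prop}\label{finite}
If $\cE(\Omega)<\infty$, then $R(t)/\sqrt t\to\cE(\Omega)/(256\sqrt\pi)$. Moreover, the Brownian loop $\omega$ has a bay with positive probability.
\end{prop}

\begin{proof}
In \eqref{RB}, the loops with $\sqrt t\,\diam K_\omega>r_1$ contribute an exponentially small amount. For the remaining loops, Proposition \ref{limit} and dominated convergence give
\[
\lim_{t\downarrow0}\frac{R(t)}{\sqrt t}=c_+\int\kappa_+^2\,ds+c_-\int\kappa_-^2\,ds,
\qquad c_\pm=\frac1{64\pi^2}\,\E\int\ell_\pm^2\,du .
\]
The constants do not depend on $\Omega$. Comparing with \eqref{classical}, first for a disk and then for a smooth non-convex drum, we find $c_+=c_-=1/(256\sqrt\pi)$. Finally, $c_->0$ means that bays occur with positive probability.
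\end{proof}

\section{Singular boundaries and their contribution}\label{s:singular}

We return to an arbitrary drum of finite perimeter, and we fix one set $S$ that has a bay. Constants may now depend on $S$ and $\Omega$. The aim of this section is the following statement.

\begin{prop}\label{regularity}
If $\liminf_{r\to0}r^{-3}B(rS)<\infty$, then $\cE(\Omega)<\infty$.
\end{prop}

We fix a compact segment $I$ in a bay of $S$, denote its length by $3\ell$, and put $d=r\ell$. The proof first bounds the convex part of the curvature, then excludes corners, and finally bounds the concave part.

\subsection{Short chords and corners}
A \emph{chord} is a component of the intersection of $\Omega$ with a line. Let $\mu_\Omega(d)$ be the number of chords of length at most $d$, integrated over all lines with respect to the invariant measure $dp\,d\vartheta$, where $p\in\R$ and $0\le\vartheta<\pi$.

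\begin{lemma}\label{chords}
If $r^2|K|<|\Omega|/2$, then $B_\Omega(rS)\ge d\,\mu_\Omega(d)/4\pi$.
\end{lemma}

\begin{proof}
A chord of length at most $d$ divides $\Omega$ into two components. One of them, say $\Omega^+$, has area at least $|\Omega|/2$. Place $rK$ so that the segment $rI$ covers the chord, with $rK$ on the side of $\Omega^+$. We may slide $rK$ along the line through a distance at least $d$ while doing so.

In each such position the chord is an arc. The component $V$ that it borders is a proper subset of the connected set $\Omega^+$, because its area is too small. So $V$ is bordered by a second arc, and $n_V\ge2$. For a given $g$, the number of chords obtained in this way is at most $\sum_{n_V\ge2}n_V\le2b_1(g)$. The measure $2\pi m$ is the product of the measure on oriented lines and the length of sliding. Hence $2\int b_1\,dm\ge d\,\mu_\Omega(d)/2\pi$, and \eqref{positive} completes the proof.
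\end{proof}

\begin{lemma}\label{corners}
If $\Omega$ has a corner, then $B(rS)\ge cr^2$ for some $c>0$ and all small $r$.
\end{lemma}

\begin{proof}
We use the notation of Section \ref{s:heat}. Suppose that $\sigma<\pi$, and choose $U$ inside a sector of opening less than $\pi$. Consider the lines that are nearly perpendicular to the axis and cross it at a distance less than $c_1d$ from $p$, with $c_1$ small. Each of them meets $U$ near $p$, since it crosses the image of the radius. The chord through such a point cannot leave $U$, because $\Omega\cap\pa U$ stays away from $p$. It therefore lies in the sector and has length at most $d$. Thus $\mu_\Omega(d)\ge cd$, and Lemma \ref{chords} applies.

Suppose that $\sigma>\pi$. Near $p$, the drum contains an open sector $\Sigma$ of opening greater than $\pi$, whose complement is a closed convex cone. Position $S$ so that $p$ lies in the interior of $K$, very close to the midpoint of $I$, with the cone pointing along the outer normal of $I$. The cone then meets $K$ in a small triangle disjoint from $S$. So there is a nonempty bounded open set of motions for which $gS\subset\Sigma$ and $p\in gK$. Since $p\notin\Omega$, dilating about $p$ gives $\int b_2\,dm\ge cr^2$ for the set $rS$.
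\end{proof}

\subsection{The convex part of the curvature}

\begin{lemma}\label{convexpart}
Under the hypothesis of Proposition \ref{regularity}, the curve $\gamma$ is $C^1$. Its tangent angle has locally bounded variation, and the positive part $\kappa_+$ of the measure $\kappa=\theta'$ belongs to $L^2$.
\end{lemma}

\begin{proof}
Let $r\to0$ along a sequence on which $B(rS)\le Cr^3$. We first work with the analytic Jordan curve $\gamma_\rho=\pa\Omega_\rho$, parametrized by arclength from $\varphi(\rho)$. Its tangent angle at $\varphi(\rho e^{i\alpha})$ is
\[
\theta_\rho=\alpha+\frac\pi2+\arg\varphi'(\rho e^{i\alpha}).
\]
Let $A(s)$ be the set of $\psi\in(0,\pi)$ for which the ray from $\gamma_\rho(s)$ in the direction $\theta_\rho(s)+\psi$ meets $\pa\Omega_\rho$ again within distance $d$. Let $a(s)$ be the measure of $A(s)$. In the coordinates $(s,\psi)$ the measure on lines is $\sin\psi\,ds\,d\psi$, and each chord has two ends. Hence
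\[
\mu_{\Omega_\rho}(d)=\frac12\int\!\!\int_{A(s)}\sin\psi\,d\psi\,ds\ge\frac1{\pi^2}\int a(s)^2\,ds.
\]
By Lemma \ref{chords} and the convergence $B_{\Omega_\rho}\to B_\Omega$,
\begin{equation}\label{abound}
\limsup_{\rho\to1}\int a(s)^2\,ds\le Cd^2,
\end{equation}
where the integral is over one period.

For $s\le s'<s+L(\Omega_\rho)$, let $\Theta(s,s')$ be the continuous argument of $\gamma_\rho(s')-\gamma_\rho(s)$ with $\Theta(s,s)=\theta_\rho(s)$. Suppose that $0<\psi<\min\{\pi,\Theta(s,s+d)-\theta_\rho(s)\}$. By continuity there is $v\in(0,d)$ with $\Theta(s,s+v)=\theta_\rho(s)+\psi$, so $\psi\in A(s)$. Thus $\Theta(s,s+d)-\theta_\rho(s)\le a(s)$ unless $a(s)=\pi$. Looking backwards from $s+d$, we find in the same way that $\theta_\rho(s+d)-\Theta(s,s+d)\le a(s+d)$ unless $a(s+d)=\pi$. Adding these,
\begin{equation}\label{onesided}
\theta_\rho(s+d)-\theta_\rho(s)\le a(s)+a(s+d)
\end{equation}
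outside a set whose measure in each period is at most $C\int a^2$.

Let $T_J(x)=\max\{-J,\min\{x,J\}\}$, and let $\xi\ge0$ be a smooth function supported in $(-2L,2L)$. By \eqref{abound} and \eqref{onesided},
\[
\limsup_{\rho\to1}\int T_J(\theta_\rho(s))\,\frac{\xi(s-d)-\xi(s)}d\,ds\le C\|\xi\|_{L^2}+CJd\,\|\xi\|_{L^\infty},
\]
with $C$ independent of $J$ and $d$. As $\rho\to1$, the angles $\theta_\rho$ converge for almost every $\alpha$ to a finite limit $\theta$, and $\gamma'=e^{i\theta}$. The arclength elements converge in $L^1(d\alpha)$. Changing variables to $\alpha$, we may therefore replace $\theta_\rho$ by $\theta$ on the left. Letting $d\to0$ gives
\[
-\int T_J(\theta)\,\xi'\,ds\le C\|\xi\|_{L^2}.
\]
Approximating indicator functions by $\xi$ and letting $J\to\infty$, we get $\theta(s')-\theta(s)\le C\sqrt{s'-s}$ for almost all $s<s'$ in $(-2L,2L)$. So $\theta$ is locally essentially bounded, and the truncation can be dropped. Thus $\theta'(\xi)\le C\|\xi\|_{L^2}$ for all $\xi\ge0$. The positive functional $\xi\mapsto\sup\{\theta'(\xi_1):0\le\xi_1\le\xi\}$ obeys the same bound. It is therefore given by an $L^2$ function, and its difference with $\theta'$ is a positive measure.

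Consequently $\theta$ has locally bounded variation, and $\gamma$ has one-sided tangents everywhere. By Lemma \ref{corners} there are no corners, so the jumps of $\theta$ are multiples of $2\pi$. They are negative and finite in number in each period. Removing them leaves a continuous tangent angle with the same $\kappa_+$.
\end{proof}

\subsection{The concave part of the curvature}

\begin{proof}[Proof of Proposition \ref{regularity}]
By Lemma \ref{convexpart}, the curve is $C^1$, so Lemma \ref{types} applies. It remains to show that the non-atomic measure $\kappa_-$ belongs to $L^2$. Put
\[
q(s)=\kappa_-([s,s+d]),\qquad X=\{s: q(s)>100\,r\diam K\cdot M\kappa_+(s)\}.
\]
The function $q$ tends to zero uniformly with $r$. We claim that, for small $r$, the triple $(s,u,\psi)$ is a crossing of type 2 for $rS$ whenever $s\in X$, the parameter $u$ belongs to the first third of $rI$, and $\psi$ is small and negative with
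\[
q(s)/16<\tan|\psi|<q(s)/8.
\]

Write $q=q(s)$, and let $(x(v),y(v))$ be the coordinates of $\gamma(s+v)$ in the box at $s$. Only the range $|v|\le2r\diam K$ is relevant. There we have $|v|/2\le|x(v)|\le|v|$ and $|v|M\kappa_+(s)<q/50$. We use the inequality $\sin(z_1-z_2)\le z_1-z_2/2$, valid for $z_1,z_2\ge0$ with $|z_1-z_2|\le1$. For $v\ge2d$ it gives
\[
y(v)=\int_0^v\sin\big(\theta(s+v')-\theta(s)\big)\,dv'
\le v^2M\kappa_+(s)-\frac{(v-d)q}2\le-\frac{vq}8<x(v)\tan\psi.
\]
For $v<0$ we have
\[
y(v)\le v^2M\kappa_+(s)<\frac{|v|q}{50}<x(v)\tan\psi.
\]
The set $g(rK)$ lies on or above the line $y=x\tan\psi$. So its points on or below the graph satisfy $0\le x\le2d$. Since $\gamma$ is $C^1$, they lie within $o(r)$ of the segment $g(rI)$, uniformly in $s$. For small $r$ none of them belongs to $g(rS)$, and those on the boundary of $g(rK)$ lie in the bay, at or after the crossing. This proves the claim.

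It now follows from \eqref{Bformula} that $B(rS)\ge cr\int_Xq^2\,ds$. Outside $X$ we have $q\le CrM\kappa_+$, and $M\kappa_+\in L^2$. Along a sequence on which $B(rS)\le Cr^3$, the functions $q/d$ are therefore bounded in $L^2$. They converge to $\kappa_-$ as distributions, so $\kappa_-\in L^2$.
\end{proof}

\section{Spectral determination}\label{s:proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th:heat}}]
Suppose that $L<\infty$. By \eqref{RB} and Proposition \ref{defect},
\begin{equation}\label{Rlower}
R(t)\ge\frac{\E\max\{B(\sqrt t\,\omega),0\}}{4\pi t}-\frac1{4\pi}\,\E\big[\,|K_\omega|\,\mathbf 1_{t|K_\omega|\ge|\Omega|}\big].
\end{equation}
The quantity subtracted is at most $\frac16$ by \eqref{hull}. It is at most $Ce^{-c|\Omega|/t}$ because $|K_\omega|$ has exponential tails. This proves (2). Part (1) follows from Proposition \ref{perimeter} when $L=\infty$, and from that proposition together with (2) when $L<\infty$.

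When $\cE(\Omega)<\infty$, part (3) is Proposition \ref{finite}. Suppose that $\cE(\Omega)=\infty$. By Proposition \ref{regularity}, $r^{-3}B(r\omega)\to\infty$ for every loop that has a bay, and these loops have positive probability. Fatou's lemma in \eqref{Rlower} gives $R(t)/\sqrt t\to\infty$. Part (4) follows in the same way from Lemma \ref{corners}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th:main}}]
The heat trace determines $|\Omega|$ by \eqref{fk}, and then $L(\Omega)$ by Theorem \ref{th:heat}(1). If $L(\Omega)=\infty$, the bending energy is infinite by definition. Otherwise the heat trace determines $R(t)$, and hence $\cE(\Omega)$ by Theorem \ref{th:heat}(3).
\end{proof}

For Theorem \ref{th:oval} we need the uniqueness of energy minimizers near the circle. Such a result underlies \cite{wat}. We include a proof, since we need it for $W^{2,2}$ curves that are not assumed to be simple.

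\begin{prop}\label{minimizer}
Let $\eps>0$ be small. Among closed unit speed $W^{2,2}$ curves of length $2\pi$ that enclose signed area $\pi-\eps^2$, the bending energy has a minimizer, which is unique up to rigid motions and shifts of the parameter. It is simple and real analytic.
\end{prop}

\begin{proof}
Consider first curves near the unit circle. After a rotation, $\gamma'(s)=e^{i(s+u(s))}$, where $u\in W^{1,2}(\R/2\pi\Z)$ has mean zero. The energy is $\cE=2\pi+\int u'^2$. By the implicit function theorem, the closing condition $\int e^{i(s+u)}\,ds=0$ expresses small $u$ as a smooth function $u=v+O(\|v\|^2)$ of its projection $v$ onto the Fourier modes $|n|\ge2$.

If $\gamma'=\sum_{j\ne0}c_je^{ijs}$, then $\sum|c_j|^2=1$, and the signed area $\mathcal A$ satisfies $\pi-\mathcal A=\pi\sum|c_j|^2(1-1/j)$. For $n\ne0$ we have $c_{n+1}=i\hat u(n)$ to first order. Put $v=\eps w$. Then
\[
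F_\eps(w)=\frac{\cE-2\pi}{\eps^2},\qquad G_\eps(w)=\frac{\pi-\mathcal A}{\eps^2}
\]
extend smoothly in $(\eps,w)$ to $\eps=0$, with
\[
F_0(w)=2\pi\sum_{|n|\ge2}n^2|\hat w(n)|^2,\qquad
G_0(w)=\pi\sum_{|n|\ge2}\frac{n^2}{n^2-1}|\hat w(n)|^2 .
\]
The form $F_0-6G_0$ vanishes on the modes $n=\pm2$ and is coercive on the modes $|n|\ge3$. Let $w_0$ be the positive multiple of $\cos2s$ with $G_0(w_0)=1$. Suitable multiples of $w_0$ give admissible curves with $F_\eps=6+o(1)$.

Minimizers exist by weak compactness in $W^{2,2}$. As $\eps\to0$, any weak limit of minimizers has length $2\pi$ and signed area $\pi$. By the isoperimetric inequality it is a positively oriented unit circle. The convergence holds in $C^1$, so for small $\eps$ the minimizers are simple and have the form considered above. The corresponding functions $w_\eps$ are bounded in $W^{1,2}$ and satisfy $F_0(w_\eps)-6G_0(w_\eps)\le o(1)$. Shift the parameter so that $\hat w_\eps(2)\ge0$. Then $w_\eps\to w_0$ in $W^{1,2}$.

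In the subspace where $\hat w(2)$ is real, $w_0$ is a non-degenerate minimum of $F_0$ on $\{G_0=1\}$. Indeed, the tangent space consists of the modes $|n|\ge3$, on which $F_0-6G_0$ is coercive. By the implicit function theorem, $F_\eps$ has exactly one critical point on $\{G_\eps=1\}$ near $w_0$ in this subspace. This proves uniqueness. The Lagrange equation has the form $\theta''=(c+c'\gamma)\cdot\gamma'$, with constants $c\in\R^2$ and $c'\in\R$. Together with $\gamma'=e^{i\theta}$ this is an analytic system of ordinary differential equations, so the minimizer is analytic.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th:oval}}]
Let $O_\eps$ be the interior of the curve in Proposition \ref{minimizer}, and let $\Omega$ be a drum isospectral to it. Then $|\Omega|=\pi-\eps^2$. By Theorem \ref{th:main}, the boundary curve $\gamma$ of $\Omega$ is of class $W^{2,2}$, has length $2\pi$, and has the same energy as $\pa O_\eps$. Its signed area is $\lim_{\rho\to1}|\Omega_\rho|=|\Omega|$. So $\gamma$ is a minimizer, and it is congruent to $\pa O_\eps$. A domain of finite area whose boundary is a Jordan curve is the interior of that curve. Hence $\Omega$ is congruent to $O_\eps$.
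\end{proof}

\begin{remark}\label{holes}
Without a topological hypothesis, the short time expansion of the heat trace cannot detect corners. Remove a polygonal hole from a smooth drum, and let $\sigma_j$ be its angles, measured in the remaining domain. By locality and the formula of \cite{vs}, the hole changes the coefficients of $t^{-1}$ and $t^{-1/2}$ and adds
\[
\sum_j\frac{\pi^2-\sigma_j^2}{24\pi\sigma_j}
\]
to the constant term. It changes no other coefficient. This sum is negative for a convex hole and positive for a hole with a sufficiently sharp notch, so it vanishes for some holes. For those holes the expansion has the form \eqref{classical}, with constant term $\frac16$, although the domain has corners.
\end{remark}

\end{document}
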